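\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\def\R{\mathbb R}
\def\cL{\mathcal L}
\def\cG{\mathcal G}
\def\cK{\mathcal K}
\def\cO{\mathcal O}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\vp{\varphi}
\def\ep{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Overdetermined problems in helicoidal domains]{Overdetermined elliptic problems in helicoidal domains diffeomorphic to a half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\noindent\textbf{Abstract} We construct domains $\Omega\subset\R^3$, invariant under a screw motion and diffeomorphic to a half-space, in which the overdetermined problem
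\[
\Delta U+f(U)=0\ \text{ in }\Omega,\qquad U=0,\quad \partial_\nu U=\text{constant}\ \text{ on }\partial\Omega
\]
has a positive bounded solution. The class of nonlinearities is wide and includes $f\equiv1$, $\lambda U$, $U^p-U$ and $U-U^3$. Thus the conjecture of Berestycki, Caffarelli and Nirenberg fails in every dimension $N\ge3$ even when $\partial\Omega$ is diffeomorphic to $\R^{N-1}$. This answers a question of Ros, Ruiz and Sicbaldi, who proved that it holds for $N=2$. It also shows that Meeks' theorem on the ends of constant mean curvature surfaces has no counterpart for overdetermined problems in $\R^3$. The proof uses a global continuation argument that ends with the pinching of a neck.

\noindent\textbf{Keywords}: Overdetermined boundary conditions; Serrin domains; screw motions; topological degree.

\section{Introduction and statement of the main results}

We study unbounded domains $\Omega\subset\R^N$ that support a bounded solution of
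\begin{equation}\label{main}
\begin{cases}
\Delta U+f(U)=0&\text{in }\Omega,\\
U>0&\text{in }\Omega,\\
U=0&\text{on }\partial\Omega,\\
\partial_\nu U=-c&\text{on }\partial\Omega.
\end{cases}
\end{equation}
Here $f:[0,+\infty)\to\R$ is locally $C^{1,\alpha}$ with $0<\alpha<1$, $c$ is a positive constant and $\nu$ is the outer unit normal.

\medskip

Serrin \cite{S71} proved that the only bounded domains in which \eqref{main} can be solved are balls. For unbounded domains the subject has been guided by the following statement of Berestycki, Caffarelli and Nirenberg \cite{BCN97}.

\medskip

BCN Conjecture. If \eqref{main} has a bounded solution in a smooth domain with connected complement, then the domain or its complement is a ball, a half-space or a cylinder $B^k\times\R^{N-k}$.

\medskip

Sicbaldi \cite{S10} disproved it for $f(U)=\lambda U$ with domains of onduloid type. Further examples of this kind were found by Schlenk and Sicbaldi \cite{SS12}, by Fall, Minlend and Weth \cite{FMW17} for $f\equiv1$, and by Ruiz, Sicbaldi and Wu \cite{RSW22} for general $f$. There are also counterexamples among exterior domains \cite{RRS20}. For $f$ of Allen--Cahn type, del Pino, Pacard and Wei \cite{DPW15} obtained domains close to large dilations of minimal and constant mean curvature (CMC) hypersurfaces.

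Ros, Ruiz and Sicbaldi \cite[Section 1]{RRS17} observed that the known counterexamples have topologically nontrivial boundary, except for the epigraphs of \cite{DPW15}, which need $N\ge9$. They therefore raised the question of whether the conjecture holds when $\partial\Omega$ has the topology of $\R^{N-1}$ and $N\le8$. They proved that it does for $N=2$ and every locally Lipschitz $f$: such a domain is a half-plane. To our knowledge the cases $3\le N\le8$ have remained open, and for $f\equiv1$ or $f(U)=\lambda U$ so have all the cases $N\ge3$.

\medskip

The analogy with CMC surfaces suggests a positive answer in $\R^3$ for these two nonlinearities. Meeks \cite{M88} proved that a properly embedded surface of finite topology and nonzero constant mean curvature cannot have exactly one end, and that each of its ends stays at bounded distance from a line. Korevaar, Kusner and Solomon \cite{KKS} then showed that a surface with two ends is a Delaunay surface. In the plane this picture has been confirmed for \eqref{main}. Ros and Sicbaldi \cite{RS13} proved both statements of Meeks when $f(t)\ge\lambda t$, $\lambda>0$. For constant $f$, Cerezo, Fern\'andez and Mira \cite{CFM} found a complete Delaunay-type family of bands, and Hauswirth and Mira \cite{HM} proved that there are no other bands. In higher dimensions, a domain contained in a cylinder is known to be rotationally symmetric \cite{RS13}.

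\medskip

We show that the question of \cite{RRS17} has a negative answer for every $N\ge3$, and that both statements of Meeks fail for \eqref{main} in $\R^3$. Let $F(t)=\int_0^tf$. We need two hypotheses.

\medskip

\textbf{Assumption 1:} There is $M>0$ such that $F(t)<F(M)=c^2/2$ for $0\le t<M$, and $f(M)>0$.

\medskip

This says exactly that \eqref{main} is solvable in some interval $(-d,d)$. We denote the solution by $V$. It is even, $V(0)=M$, and $V'<0$ in $(0,d]$. The second hypothesis serves only to bound solutions from above.

\medskip

\textbf{Assumption 2:} One of the following conditions holds:
\begin{itemize}
\item[(a)] $f(A)<0$ for some $A>M$;
\item[(b)] there are $\Lambda,p\ge1$ such that $-\Lambda\le f(t)\le\Lambda(1+t)^p$ for $t\geq0$, and $f(t)\ge1/\Lambda$ for $t\ge\Lambda$.
\end{itemize}

\begin{theorem}\label{T1}
Under Assumptions 1 and 2 there is $h_0>0$ with the following property. For every $h>h_0$ and every sufficiently large $\rho$ there is a continuous function $\Phi:[\rho,+\infty)\to[0,\pi h_0]$, vanishing only at $\rho$, such that
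\[
\Omega=\big\{(r\cos\theta,\,r\sin\theta,\,h\theta+y)\ :\ r>\rho,\ \theta\in\R,\ |y|<\Phi(r)\big\}
\]
is a $C^{2,\alpha}$ domain and \eqref{main} has a bounded solution $U\in C^{2,\alpha}_{loc}(\overline\Omega)$. Moreover:
\begin{itemize}
\item[(i)] a diffeomorphism of $\R^3$ maps $\Omega$ onto a half-space;
\item[(ii)] $\Omega$ and $U$ are $C^\infty$ if $f$ is $C^\infty$;
\item[(iii)] if $f(t)\ge0$ for $M\le t\le\sup U$, then $\Phi(r)\to d$ as $r\to+\infty$.
\end{itemize}
\end{theorem}

The domain is a thick spiral ramp, unbounded in the radial direction, whose rounded inner edge touches the cylinder $r=\rho$ along a helix. It has one end, and this end is not at bounded distance from any line. The products $\Omega\times\R^{N-3}$ are diffeomorphic to a half-space for every $N\geq3$. By \cite{RRS17}, the restriction on the dimension is sharp.

Our proof also gives a slab with one hole.

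\begin{theorem}\label{T2}
Let $N\ge3$. Under Assumptions 1 and 2, for every sufficiently large $\rho$ there is a bounded continuous $\Phi:[\rho,+\infty)\to[0,+\infty)$, vanishing only at $\rho$, such that
\[
\Omega=\big\{(x',y)\in\R^{N-1}\times\R\ :\ |x'|>\rho,\ |y|<\Phi(|x'|)\big\}
\]
is a $C^{2,\alpha}$ domain in which \eqref{main} has a bounded solution. Statements (ii) and (iii) hold as well.
\end{theorem}

For $N=3$ the boundary of this domain is a properly embedded annulus, and neither of its two ends is contained in a cylinder.

Assumptions 1 and 2 hold, for instance:
\begin{itemize}
\item[(1)] for $f\equiv1$ and for $f(U)=\lambda U$, $\lambda>0$, with any $c>0$;
\item[(2)] for $f(U)=U^p$ and for $f(U)=U^p-U$, with any $p>1$ and $c>0$;
\item[(3)] for $f(U)=U-U^3$, with $0<c<1/\sqrt2$.
\end{itemize}
For small $c$ only the behavior of $f$ near $0$ matters, so that $f(U)=\lambda e^U$, $\lambda>0$, is covered too.

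\begin{corollary}\label{C3}
If $f(0)>0$, or if $f(0)=0<f'(0)$, then for every $N\ge3$ and every small $c>0$ problem \eqref{main} has a bounded solution in a domain of $\R^N$ that is diffeomorphic to a half-space and is not a half-space.
\end{corollary}

These domains are not obtained by perturbing a known solution. By symmetry, \eqref{main} reduces to a planar problem with a positive drift term $b(x)u_x$, where $x$ measures the distance to the cylinder $r=\rho$. We reflect this problem across $x=0$ and look first for two-ended bands $\{|y|<\vp(x)\}$, with the value $a=u(0,0)$ prescribed. A degree argument gives such a band for every $a\in(0,M]$. The main point is that the drift acts as a friction: it makes a certain flux essentially increasing in $x$, and this prevents all the necks in $x>0$ from closing. As $a\to0$ the neck at $x=0$ does close, and we prove that each half of the limit is a regular domain. To make the problem Fredholm we add a small constant to the drift, in the spirit of the limiting absorption principle, and remove it at the end.

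Several tools come from earlier work. The flux is the analogue of the one in \cite{KKS} and of the flow force of water waves \cite{B84}. Hauswirth and Mira \cite{HM} use it, in a setting where it is conserved, to keep necks from collapsing. Friction plays a similar role in the ODE for Hsiang's equivariant CMC hypersurfaces \cite{H82}. Our curvature estimate combines a blow-up, as in \cite{RRS17}, with the Sternberg--Zumbrun inequality \cite{SZ98}, which Farina and Valdinoci \cite{FV10} brought to overdetermined problems. The proof of (iii) adapts the flux function of Kozlov, Lokharu and Wheeler \cite{KLW,L20}. Screw-motion invariant entire solutions of the Allen--Cahn equation were built, by different methods, in \cite{DMP12}.

\medskip

Section 2 contains the reduction to the plane. In Section 3 we prove a priori estimates, and in Section 4 we study the flux. Section 5 sets up the functional framework, and Section 6 gives the existence of bands. In Section 7 we pinch the neck and prove the results stated above.

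\section{Reduction to a planar problem and some preliminaries}

Replacing $U$ by $U/c$ and $f(t)$ by $f(ct)/c$, we assume from now on that $c=1$.

Let $(r,\theta,x_3)$ be cylindrical coordinates in $\R^3$, and put $y=x_3-h\theta$ and $q=r/\sqrt{r^2+h^2}$. If $U$ depends only on $(r,y)$, then
\[
\Delta U=U_{rr}+r^{-1}U_r+q^{-2}U_{yy},\qquad|\nabla U|^2=U_r^2+q^{-2}U_y^2 .
\]
We introduce the variable $x=\int_\rho^r q^{-1}dr$ and write $U=q\,u(x,y)$. A computation gives $\Delta U+f(U)=q^{-1}\big(\Delta u+b_0u_x+g_0(x,u)\big)$, where
\begin{equation}\label{heli}
b_0(x)=\frac{r^2+2h^2}{(r^2+h^2)^{3/2}},\qquad g_0(x,t)=q\,f(qt)+\frac{h^2(h^2-2r^2)}{(r^2+h^2)^3}\,t .
\end{equation}
Moreover $|\nabla U|=|\nabla u|$ at the points where $u=0$. For Theorem \ref{T2} we take $x=|x'|-\rho$, $U=u(x,y)$ and
\begin{equation}\label{rot}
b_0(x)=\frac{N-2}{\rho+x},\qquad g_0(x,t)=f(t).
\end{equation}
In both cases we are led to a planar problem of the form
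\begin{equation}\label{P}
\begin{cases}
\Delta u+b(x)u_x+g(x,u)=0,\quad u>0&\text{in }D,\\
u=0,\quad|\nabla u|=1&\text{on }\partial D.
\end{cases}
\end{equation}

We fix a number $A>M$. Under Assumption 2(a) it is the number given there. Under Assumption 2(b) it will be chosen after Lemma \ref{Lsup}. We call a pair of $C^1$ functions $(b,g)$ \emph{$\rho$-admissible} if, for $x\ge0$ and $0\le t\le A$,
\begin{gather}
\frac1{2(\rho+x)}\le b\le\rho^{-1/2},\qquad|b'|\le b,\label{adb}\\
|g-f|\le\frac1{\rho+x},\qquad|g_x|\le\frac1{(\rho+x)^2},\qquad|g_t|\le1+\max_{[0,A]}|f'|.\label{adg}
\end{gather}
In \eqref{heli}, if $\rho\ge h$, we have $r\le\rho+x\le\sqrt2\,r$, $b_0=r^{-1}+O(h^2r^{-3})$, $b_0'=O(r^{-2})$, $g_0-f=O(h^2r^{-2})$ and $\partial_xg_0=O(h^2r^{-3})$. Hence, in both \eqref{heli} and \eqref{rot}, if $\rho$ is large in terms of $f$ and of $h$ or $N$,
\begin{equation}\label{family}
\big(b_0+\beta,\ f+\tau(g_0-f)\big)\ \text{ is $\rho$-admissible for all }\beta\in[0,1/\rho],\ \tau\in[0,1].
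\end{equation}
We always extend $b$ to $x<0$ as an odd function, with a jump at $0$, and $g$ as an even function of $x$. We write $\cL=\Delta+b\,\partial_x$.

\begin{definition}
A \emph{band} with $\rho$-admissible coefficients $(b,g)$ consists of an even, positive function $\vp\in C^2(\R)$ that tends to $d$ at infinity, and a solution $u\in C^2(\overline D)$ of \eqref{P} in $D=\{|y|<\vp(x)\}$, even in $x$ and in $y$, such that
\[
u\le A,\qquad u_y\le0\ \text{ for }y\ge0,\qquad u(0,0)\le M.
\]
\end{definition}

We extend $u$ by $0$ outside $D$, and denote by $\Gamma$ the graph of $\vp$ and by $\kappa$ its curvature. Since $u_x=0$ on $\{x=0\}$, the function $bu_x$ is locally Lipschitz in $\overline D$ in spite of the jump of $b$. Thus $u\in W^{3,k}_{loc}(D)$ for all $k<\infty$, and almost everywhere
\begin{equation}\label{der}
\cL u_y+g_tu_y=0,\qquad\cL u_x+g_tu_x=-b'u_x-g_x .
\end{equation}
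On $\Gamma$ we have $\nabla u=-\nu$. Differentiating $|\nabla u|^2=1$ along $\Gamma$, we see that $\nu$ is an eigenvector of $D^2u$. Therefore
\begin{equation}\label{robin}
\partial_\nu\nabla u=-u_{\nu\nu}\nabla u\quad\text{on }\Gamma.
\end{equation}
The function $\psi=-u_y$ equals $(1+\vp'^2)^{-1/2}$ on $\Gamma$. By the strong maximum principle and Hopf's lemma,
\begin{equation}\label{mono}
\psi>0\ \text{ in }\overline D\cap\{y>0\},\qquad\psi_y>0\ \text{ on }\{y=0\}.
\end{equation}

We will use the following standard regularity result; see \cite{KN77} and \cite[Lemma 2.1]{RRS17}.

\begin{lemma}\label{Lreg}
Let $u$ be positive on one side of a $C^1$ arc and $C^1$ up to it. Assume that $\Delta u$ is bounded, and that $u=0$ and $|\nabla u|=1$ on the arc. Then $u$ and the arc are locally $C^{1,\gamma}$ for some $\gamma\in(0,1)$. If $\Delta u\in C^{k,\gamma}$ for some $k\geq0$ and $\gamma\in(0,1)$, they are locally $C^{k+2,\gamma}$. Their $C^{2,\gamma}$ norms are locally bounded in terms of their $C^{1,\gamma}$ norms and of the $C^{0,\gamma}$ norm of $\Delta u$.
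\end{lemma}

\begin{proof}
After a rotation, $\nabla u=(1,0)$ at the point considered. The relation $u(X(s,y),y)=s$ defines a $C^1$ function $X$ in a small half-disc contained in $\{s\ge0\}$. Let $e(\xi)=(1+\xi_1^2+\xi_2^2)/(2\xi_1)$, whose Hessian is positive definite for $\xi_1>0$. Then
\[
\operatorname{div}\big(\nabla e(\nabla X)\big)=-(\Delta u)(X,y)\ \text{ for }s>0,\qquad e_{\xi_1}(\nabla X)=\tfrac12(1-|\nabla u|^2)=0\ \text{ for }s=0.
\]
This is a uniformly elliptic conormal problem with bounded right-hand side, so $\nabla X$ is H\"older continuous up to $s=0$ \cite{Li88}. The other claims follow from Schauder estimates for tangential difference quotients and from the equation.
\end{proof}

\section{A priori estimates for bands}

In Sections 3 and 4, the constants and the meaning of ``$\rho$ large'' depend only on $f$ and $A$, unless we say otherwise.

\begin{lemma}\label{Lsup}
For $\rho$ large, every band satisfies $|\nabla u|\le L$ for a constant $L$. Under Assumption 2(b) it also satisfies $u\le A_0$, where $A_0$ depends only on $\Lambda$ and $p$.
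\end{lemma}

\begin{proof}
In case (b), after doubling $\Lambda$, we have $-\Lambda\le g(x,u)\le\Lambda(1+u)^p$ in $D$, and $g(x,u)\ge1/\Lambda$ wherever $u>\Lambda$. In case (a) the same holds with $p=1$ and some $\Lambda\ge A$. We use two local estimates, in which $C$ depends only on $\Lambda$, $p$ and a given number $K$.

First, if $B_r(z)\subset D$, $r\le K$ and $m:=\inf_{B_{r/2}(z)}u\le K$, then
\begin{equation}\label{harn}
u(z)+r|\nabla u(z)|\le C(m+r^2).
\end{equation}
Indeed, $\cL u\le\Lambda$, and in the plane the weak Harnack inequality holds with any finite exponent \cite[Theorem 8.18]{GT}. So the $L^{2p}$ mean of $u$ in $B_{7r/8}(z)$ is at most $C(m+r^2)$, and the $L^2$ mean of $\cL u$ there is at most $C$. By \cite[Theorem 8.17]{GT}, $u\le C(m+r^2)$ in $B_{3r/4}(z)$. The interior gradient estimate gives \eqref{harn}.

Second, if $v\ge0$ and $\cL v\le\Lambda$ in $B_r(z)$, $r\le K$, and $v(z')=0$ at some $z'\in\partial B_r(z)$, then Hopf's barrier gives
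\begin{equation}\label{hopf}
\inf_{B_{r/2}(z)}v\le C\big(r|\nabla v(z')|+r^2\big).
\end{equation}

If $r=\operatorname{dist}(z,\partial D)\le1$, then \eqref{hopf} and \eqref{harn} bound $|\nabla u(z)|$. If the distance is larger and $u(z)\le\Lambda$, we use \eqref{harn} with $r=1$. Hence $|\nabla u|\le C_1$ in $\{u\le\Lambda\}$.

Now let $u(z)>\Lambda$. Let $B_\delta(z)$ be the largest disc centered at $z$ in $\{u>\Lambda\}$, and take $z'\in\partial B_\delta(z)$ with $u(z')=\Lambda$. For $r=\min\{\delta,\rho^{1/2}\}$ let $B_r(z'')\subset B_\delta(z)$ be tangent to it at $z'$. By the maximum principle, $u-\Lambda\ge(r^2-|\cdot-z''|^2)/(6\Lambda)$ in $B_r(z'')$. Comparing derivatives at $z'$ we get $r\le3\Lambda C_1$, so $\delta\le3\Lambda C_1$ for $\rho$ large. Then \eqref{hopf} for $u-\Lambda$ and \eqref{harn}, both in $B_\delta(z)$, give $u(z)\le A_0$. The gradient bound follows from \eqref{harn} as before.
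\end{proof}

In case (b) we fix $A=\max\{A_0,M\}+1$. In case (a) we have $g(x,A)<0$ for $\rho$ large, so $u$ cannot have an interior maximum with value $A$. In both cases every band satisfies
\begin{equation}\label{strict}
u<A.
\end{equation}

Next we consider $\cK(u)=|D^2u|^2-\big|\nabla|\nabla u|\big|^2\geq0$. Where $\nabla u\ne0$, it equals $|\nabla u|^2\big|\nabla(\nabla u/|\nabla u|)\big|^2$.

\begin{lemma}\label{Lsz}
If $z=(x,y)$ and $0<r<R\le\min\{y/2,\rho^{1/2}\}$, then
\[
\int_{D\cap B_r(z)}\cK(u)\le\frac{C}{\log(R/r)}+CR^2\rho^{-1/2}.
\]
\end{lemma}

\begin{proof}
With $m(x)=\exp\int_0^xb$ we have $\cL v=m^{-1}\operatorname{div}(m\nabla v)$. Let $\zeta$ be Lipschitz and supported in $\overline{B_R(z)}$, and put $\xi=\zeta|\nabla u|$. We test the equation of $\psi$ with $\xi^2/\psi$, and use \eqref{robin} and $\nabla\psi\cdot\nabla(\xi^2/\psi)\le|\nabla\xi|^2$:
\[
\int_Dm\,g_t\,\xi^2-\int_\Gamma m\,u_{\nu\nu}\,\xi^2\le\int_Dm|\nabla\xi|^2 .
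\]
Testing \eqref{der} with $\zeta^2u_y$ and $\zeta^2u_x$ and adding, we find that the left-hand side equals
\[
\int_Dm\Big(\zeta^2|D^2u|^2+\zeta\nabla\zeta\cdot\nabla|\nabla u|^2-(b'u_x+g_x)u_x\zeta^2\Big).
\]
Expanding $|\nabla\xi|^2$, we obtain
\[
\int_Dm\,\zeta^2\cK(u)\le\int_Dm\Big(|\nabla u|^2|\nabla\zeta|^2+(b'u_x+g_x)u_x\zeta^2\Big).
\]
On $B_R(z)$ the weight $m$ varies by a bounded factor, and $|b'|+|g_x|\le2\rho^{-1/2}$. It remains to take for $\zeta$ the logarithmic cutoff between the radii $r$ and $R$.
\end{proof}

For $z\in\Gamma$, let $\sigma(z)$ be the largest $\sigma$ such that $|\kappa(z)|\le1/\sigma$ and $D$ contains the open disc of radius $\sigma$ tangent to $\Gamma$ at $z$ from inside. For each band, $\sigma$ is locally bounded away from $0$. The \emph{collar} $N_s(z)$ is the set of points $z'-t\nu(z')$, where $0<t<s$ and $z'\in\Gamma$ is at arclength distance less than $s$ from $z$.

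\begin{lemma}\label{Lcol}
If $s\le1$ and $\sigma\ge s$ on $\Gamma\cap B_s(z)$, then $N_{s/2}(z)\subset D$. After the rescaling $u\mapsto u(z+s\,\cdot)/s$, the function $u$ in $N_{s/4}(z)$ and the corresponding arc of $\Gamma$ are bounded in $C^{2,\alpha}$ by a constant.
\end{lemma}

\begin{proof}
Each normal segment lies in a tangent disc, so $N_{s/2}(z)\subset D$. The rescaled arc has curvature at most $1$, and the rescaled collar is a uniformly bi-Lipschitz image of a rectangle. Since $\nabla u$ and $\Delta u$ are bounded, the rescaled $u$ is bounded in $C^{1,\alpha}$ on $N_{s/3}(z)$. Two points of this collar are joined inside it by a path of length comparable to their distance. Either $b$ is Lipschitz along the path, or the path meets $\{x=0\}$, where $u_x$ vanishes. Hence the rescaled $bu_x$, and so the rescaled $\Delta u$, is bounded in $C^{0,\alpha}$. We conclude by Lemma \ref{Lreg}.
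\end{proof}

\begin{proposition}\label{Pcurv}
For $\rho$ large, every band satisfies $\sigma(z)\ge\min\{1,y\}/C$ at all $z=(x,y)\in\Gamma$.
\end{proposition}

\begin{proof}
Otherwise there are bands and points $z_n=(x_n,y_n)\in\Gamma_n$ with $\sigma(z_n)/\ell_n\to0$, where $\ell_n=\min\{1,y_n\}$. If $\sigma<\sigma(z_n)/2$ at some point of $\Gamma_n\cap B_{\sigma(z_n)}(z_n)$, we replace $z_n$ by that point and repeat. The process stops after finitely many steps, with total displacement $o(\ell_n)$. So we may assume that Lemma \ref{Lcol} applies at $z_n$ with $s=\sigma_n/2$, where $\sigma_n=\sigma(z_n)=o(\ell_n)$.

Let $v_n=u_n(z_n+\sigma_n\,\cdot)/\sigma_n$, written in rotated coordinates $(\xi_1,\xi_2)$ such that $\nabla v_n(0)=(0,1)$. Along a subsequence, $v_n\to v$ locally uniformly in $\R^2$, and in $C^2$ in the collars up to the boundary. The limit is harmonic where it is positive. The integral of $\cK$ is scale invariant, so Lemma \ref{Lsz} with $r=\sigma_n$ and $R=\sqrt{\sigma_n\ell_n}$ gives $\cK(v)=0$ in the limit collar. Near the origin, therefore, $\nabla v$ has constant direction, the limit arc is $\{\xi_2=0\}$, and $v=\xi_2$ above it. By analytic continuation, $v=\xi_2$ in the whole half-plane $\{\xi_2>0\}$.

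Thus the rescaled domains eventually contain any compact subset of this half-plane. Near the origin they contain a collar of fixed size over an arc that converges to a segment in $C^2$. So for large $n$ they contain the tangent disc of radius $2$, and the curvature at the origin is less than $1/2$ in absolute value. This means that $\sigma(z_n)\ge2\sigma_n$, a contradiction.
\end{proof}

\begin{proposition}\label{Pheight}
There is a constant $Y$ such that, for $\rho$ large, every band satisfies $\vp\le Y$. Moreover, for each $\ep>0$ there is $C_\ep$ such that $|\vp'|\le C_\ep$ wherever $\vp\ge\ep$.
\end{proposition}

\begin{proof}
Suppose that there are bands with $\rho_n\to\infty$ and $y_n=\max\vp_n\to\infty$. Translate a highest point of $\Gamma_n$ to the origin. A subsequence of $u_n$ converges locally uniformly to a function $v$, nonincreasing in $y$, that solves $\Delta v+f(v)=0$ where it is positive. By Proposition \ref{Pcurv} and Lemma \ref{Lcol}, the convergence is $C^2$ in a collar at the origin. Lemma \ref{Lsz} with $r=1$ and $R=\min\{y_n/2,\rho_n^{1/8}\}$ gives $\cK(v)=0$ there. So near the origin $v$ depends only on $y$ in the collar, and hence equals $V(y+d)$. By unique continuation, $v=V(y+d)$ for $-2d<y<0$. This function is not monotone, and the first claim follows.

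If the second claim fails, there are bands and points $z_n\in\Gamma_n$ of height at least $\ep$ with $\psi_n(z_n)\to0$. Parametrize $\Gamma_n$ by arclength from $z_n$, starting upwards. After horizontal translations a subsequence converges to a curve, and near each point of positive height the curves and the solutions converge in $C^2$ in a collar. Consider such a point where the tangent is vertical. The limit $\psi$ is nonnegative in the collar and solves a linear elliptic equation with bounded coefficients. It vanishes at the point, and so does $\partial_\nu\psi$ by \eqref{robin}. By Hopf's lemma $\psi\equiv0$ in the collar, so the curve is vertical near the point. Starting at the initial point, we deduce that the limit curve contains an upward vertical ray. This contradicts $\vp_n\le Y$.
\end{proof}

\begin{corollary}\label{Ccomp}
For $\rho$ large, every band satisfies
\begin{equation}\label{hess}
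|D^2u|\le C/|y|\ \text{ in }D,\qquad|\kappa|\le C/y\ \text{ on }\Gamma,
\end{equation}
and $\vp$, $u$ are locally bounded in $C^{2,\alpha}$ over $\{\vp\ge\ep\}$ by a constant that depends on $\ep$.

Given bands $(\vp_n,u_n)$ and numbers $x_n$, a subsequence of $\vp_n(x_n+\cdot)$ and $u_n(x_n+\cdot,\cdot)$ converges locally uniformly to continuous functions $\vp$ and $u$ with $\{u>0\}=\{|y|<\vp(x)\}$. Over compact subsets of $\{\vp>0\}$ the convergence is $C^2$ up to the boundary. The set $\{\vp>0\}$ is dense in $\R$.
\end{corollary}

\begin{proof}
The estimates follow from Lemma \ref{Lcol} and Propositions \ref{Pcurv} and \ref{Pheight} near $\partial D$, and from interior estimates elsewhere. The functions $\max\{\vp_n,\ep\}$ are $C_\ep$-Lipschitz, so the $\vp_n$ are equicontinuous, and the convergence follows. If $\vp(x)>0$, then $u(x,\cdot)$ is nonincreasing in $[0,\vp(x)]$ with negative derivative at $\vp(x)$. Hence it is positive for $|y|<\vp(x)$.

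Finally, suppose that $\vp=0$ on an interval, and let $\zeta(x)\ge0$ be a nontrivial test function supported there. For the translated bands,
\[
2\int_\R\zeta\le\int_{\partial D_n}\zeta=-\int_{D_n}\big(\zeta\Delta u_n+\zeta'\partial_xu_n\big)\to0,
\]
which is absurd.
\end{proof}

\section{Study of the flux}

Let $G(x,t)=\int_0^tg(x,s)\,ds$. For a band and $x\ge0$ we define the \emph{flux} $H$ and the function $J$ by
\[
H(x)=\int_0^{\vp(x)}\Big(\frac{u_y^2-u_x^2+1}2-G(x,u)\Big)dy,\qquad J(x)=\int_0^{\vp(x)}u_x^2\,dy .
\]
By Lemma \ref{Lsup},
\begin{equation}\label{Hphi}
|H|\le C\vp .
\end{equation}
We differentiate $H$ and integrate the term $u_yu_{xy}$ by parts. The boundary terms add up to $u_y(u_x+\vp'u_y)=0$, and we are left with
\begin{equation}\label{Hprime}
H'=-\int_0^\vp\big(u_x(\Delta u+g)+G_x\big)\,dy=bJ-\int_0^\vp G_x(x,u)\,dy .
\end{equation}
By \eqref{adb} and \eqref{adg}, for $0\le x_1\le x_2$,
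\begin{equation}\label{almost}
\Big|H(x_2)-H(x_1)-\int_{x_1}^{x_2}bJ\Big|\le\min\Big\{\frac{AY}{\rho+x_1},\ \frac{2A}\rho\int_{x_1}^{x_2}b\vp\Big\}.
\end{equation}

Put $\omega(t)=\sqrt{1-2F(t)}$ for $0\le t\le M$, so that $|V'|=\omega(V)$. When $g=f$, the flat solution $u=V(y)$ has flux
\[
H_*=\int_0^dV'^2\,dy=\int_0^M\omega(t)\,dt>0 .
\]
Let $a=u(0,0)$. On the section $x=0$ we have $u_x=0$ and $u\le a\le M$. Using $u_y^2+\omega(u)^2\ge-2u_y\omega(u)$ we get, for $\rho$ large,
\begin{equation}\label{H0}
H(0)\ge\int_0^a\omega(t)\,dt-aY\max_{[0,A]}|g(0,\cdot)-f|\ge a/C .
\end{equation}

\begin{lemma}\label{Ldiss}
For every $\delta>0$ there is $\ep>0$ with the following property. If $I=[x_0,x_0+1]$, $x_0\ge0$, $\rho+x_0\ge1/\ep$ and $\int_IJ\le\ep$, then $|H-H_*|\le\delta$ on $I$.
\end{lemma}

\begin{proof}
Otherwise we apply Corollary \ref{Ccomp} to a sequence of counterexamples with $\ep\to0$, translated so that $I=[0,1]$. The limit $u$ does not depend on $x\in I$. Hence $\vp$ is constant on $I$, and it is positive by density. Moreover $u_{yy}+f(u)=0$ for $|y|<\vp$, with $u=0$ and $u_y=-1$ at $y=\vp$. So $\vp=d$ and $u=V$. Then $H_n\to H_*$ uniformly on $I$, a contradiction.
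\end{proof}

By \eqref{Hphi}, the next result keeps the necks open. We write $E(x)=\int_0^xbJ$.

\begin{proposition}\label{Pneck}
For $\rho$ large, every band satisfies
\[
H(x)\ge\min\Big\{\frac{H_*}4,\ \frac{H(0)+E(x)}2\Big\}\quad\text{for all }x\ge0.
\]
\end{proposition}

\begin{proof}
If $H\ge H_*/2$ somewhere in $[0,x]$, then $H(x)\ge H_*/4$ by \eqref{almost}. So assume that $H<H_*/2$ on $[0,x]$, and put $P=\int_0^xb\vp$. By \eqref{almost} it suffices to show that
\begin{equation}\label{claim}
P\le C\big(H(0)+E(x)\big).
\end{equation}
By \eqref{adb}, $b$ varies by a factor less than $3$ on intervals of length $1$.

Suppose that $x\ge1$, and take $\ep$ from Lemma \ref{Ldiss} with $\delta=H_*/2$. If $\rho\ge1/\ep$, every unit interval $I\subset[0,x]$ has $\int_IJ>\ep$, and so $\int_Ib\vp\le(3Y/\ep)\int_IbJ$. We obtain \eqref{claim} by covering $[0,x]$ with such intervals, overlapping at most twice.

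Suppose now that $x<1$. Fix a constant $t_0\in(0,A/2)$ such that $G(\cdot,t)\le1/4$ for $t\le2t_0$. There are three cases.

\textbf{Case 1:} $a\ge t_0$. Then $P\le Y\le CH(0)$ by \eqref{H0}.

\textbf{Case 2:} $a<t_0$ and $u(s,0)\ge2t_0$ for some $s\in[0,x]$. Then $u(s,y)-u(0,y)\ge t_0/2$ for $0\le y\le t_0/(2L)$. By the Cauchy--Schwarz inequality $\int_0^xJ\ge t_0^3/(8L)$, and so $P\le CE(x)$.

\textbf{Case 3:} $u\le2t_0$ in $[0,x]\times\R$. The definition of $H$ gives $\vp\le4H+2J$ on $[0,x]$. By \eqref{almost}, $H\le H(0)+E(x)+2AP/\rho$ on this interval. Since $\int_0^xb\le1$,
\[
P\le4H(0)+6E(x)+8AP/\rho,
\]
and the last term can be absorbed.
\end{proof}

\begin{proposition}\label{Pfar}
Fix $\rho$ large. Then $H(x)\to H_*$ as $x\to+\infty$, uniformly among all bands with $\rho$-admissible coefficients.
\end{proposition}

\begin{proof}
Given $\delta>0$, take $\ep$ from Lemma \ref{Ldiss} and $x_1\ge0$ with $\rho+x_1\ge\max\{1/\ep,AY/\delta\}$. By \eqref{adb}, \eqref{Hphi} and \eqref{almost}, $\int_0^\infty J/(\rho+x)\,dx\le C$. As $1/(\rho+x)$ is not integrable, there is $x_2$, independent of the band, such that $[x_1,x_2]$ contains a unit interval with $\int J\le\ep$. For the same reason there are such intervals arbitrarily far away. On all of them $|H-H_*|\le\delta$. Every $x\ge x_2$ lies between two of them, so \eqref{almost} and $bJ\ge0$ give $|H(x)-H_*|\le2\delta$.
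\end{proof}

\section{The operator $\cG$ and its linearization}

From now on $(b_0,g_0)$ is given by \eqref{heli} or \eqref{rot}, and $\rho$ is fixed so large that \eqref{family} and the results of Sections 3 and 4 hold. In Sections 5 and 6 we also fix $\beta\in(0,1/\rho]$ and $a\in(0,M]$, and for $\tau\in[0,1]$ we put
\[
b=b_0+\beta\ \ (x>0),\qquad g_\tau=f+\tau(g_0-f),\qquad a_\tau=M+\tau(a-M).
\]
To avoid a clash of notation at $\tau=0$, we write $g^\tau$ for $g_\tau$ below. Thus $g^0=f$ and $g^1=g_0$.

Let $S=\R\times[-d,d]$, with coordinates $(x,\eta)$, and fix $\mu\in(0,\alpha)$. We denote by $C^{k,\mu}_0$ the space of $C^{k,\mu}$ functions that are even in each variable and whose $C^{k,\mu}$ norm on $\{|x|\ge R\}$ tends to $0$ as $R\to\infty$. Set
\[
\cX=C^{2,\mu}_0(S),\qquad\cY=C_0^{0,\mu}(S)\times C_0^{1,\mu}(\R)\times\R .
\]

In a band, each curve $y\mapsto(y,u(x,y))$ is star-shaped with respect to the origin, because $u-yu_y>0$ in $\overline D$. This allows us to describe the domain and the solution by a single function. Let $\cO$ be the set of $w\in\cX$ such that, on $S$,
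\[
1+\eta w_\eta>0,\qquad e^wV<A,\qquad(V'+Vw_\eta)/\eta<0,
\]
where $V=V(\eta)$ and the quotient is extended to $\eta=0$ by continuity. These inequalities are strict for $w=0$, since $V''(0)=-f(M)<0$. Hence $\cO$ is an open neighborhood of $0$. For $w\in\cO$ we define $\Psi$, $\vp$ and $u$ by
\begin{equation}\label{param}
\Psi(x,\eta)=(x,\eta e^{w}),\qquad\vp(x)=d\,e^{w(x,d)},\qquad u\circ\Psi=e^wV .
\end{equation}
Then $\Psi$ is a diffeomorphism from $S$ onto $\{|y|\le\vp(x)\}$. With $k=V-\eta V'>0$, differentiation gives
\begin{equation}\label{ident}
u_y\circ\Psi=\frac{V'+Vw_\eta}{1+\eta w_\eta},\qquad(u-yu_y)\circ\Psi=\frac{e^wk}{1+\eta w_\eta}.
\end{equation}
We define $\cG:\cO\times[0,1]\to\cY$ by
\[
\cG(w,\tau)=\Big(\big(\cL u+g^\tau(x,u)\big)\circ\Psi,\ \ \tfrac12\big(1-|\nabla u|^2\big)\circ\Psi(\cdot,d),\ \ u(0,0)-a_\tau\Big).
\]
This map is $C^1$. Indeed, $\mu<\alpha$, and multiplication by $b$ is bounded from $C^{0,\mu}$ functions odd in $x$ to $C^{0,\mu}$ functions even in $x$. Every zero of $\cG$ gives a band with coefficients $(b,g^\tau)$, and $\cG(0,0)=0$.

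By \eqref{param}, a variation $\dot w$ produces the variation $(u-yu_y)\,\dot w\circ\Psi^{-1}$ of $u$. At $w=0$ this is $v=k\dot w$, and the variation of $\vp$ is $v(\cdot,d)$. Since $V'(d)=-1$ and $V''(d)=-f(0)$, the operator $T_0=D_w\cG(0,0)$ is
\[
T_0\dot w=\Big(\cL v+f'(V)v,\ \ (v_\eta-f(0)v)(\cdot,d),\ \ v(0,0)\Big),\qquad v=k\dot w .
\]

\begin{lemma}\label{Linv}
$T_0:\cX\to\cY$ is an isomorphism.
\end{lemma}

\begin{proof}
Consider the Sturm--Liouville problem
\[
-e''-f'(V)e=\gamma e\ \text{ in }(-d,d),\qquad e'(\pm d)=\pm f(0)e(\pm d),
\]
which also appears in \cite[Section 2]{RSW22}. The function $V'$ solves it with $\gamma=0$ and has exactly one zero. So the eigenvalues satisfy $\gamma_1<\gamma_2=0<\gamma_3$. Let $e_1>0$ be the first eigenfunction, normalized in $L^2$. On even functions orthogonal to $e_1$, the quadratic form of the problem is at least $\gamma_3\|\cdot\|^2$, where $\|\cdot\|$ is the norm of $L^2(-d,d)$.

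We solve $T_0\dot w=(R_1,R_2,R_3)$. Subtracting an extension of the boundary datum, we may assume that $R_2=0$. We decompose $v=v_1(x)e_1+v^\perp$ and $R_1=r_1(x)e_1+R^\perp$, where $v^\perp(x,\cdot)$ and $R^\perp(x,\cdot)$ are orthogonal to $e_1$. The equations for the two components decouple.

If $v^\perp\in\cX$ is a solution, the function $n(x)=\frac12\|v^\perp(x,\cdot)\|^2$ satisfies
\[
n''+bn'\ge\gamma_3\|v^\perp\|^2-\|R^\perp\|\,\|v^\perp\|.
\]
Evaluating at a maximum of $n$ gives $\sup_x\|v^\perp\|\le\gamma_3^{-1}\sup_x\|R^\perp\|$. By local elliptic estimates,
\begin{equation}\label{perp}
\|v^\perp\|_{\cX}\le C\|R^\perp\|_{C^{0,\mu}} .
\end{equation}
If $R^\perp$ has compact support, the Lax--Milgram theorem gives a solution in $H^1(S)$ with the weight $\exp\int_0^xb\ge1$. It belongs to $\cX$ by local estimates. By density and \eqref{perp}, there is a unique solution $v^\perp$ for every $R^\perp$.

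The first component solves $v_1''+bv_1'-\gamma_1v_1=r_1$ for $x>0$, with $v_1'(0)=0$. The value $v_1(0)$ is fixed by $v_1(0)e_1(0)+v^\perp(0,0)=R_3$. Since $-\gamma_1>0$ and $b\to\beta>0$, this equation is exponentially stable. Hence the unique solution, extended evenly, belongs to $C_0^{2,\mu}(\R)$.
\end{proof}

\begin{lemma}\label{Lfred}
At every zero of $\cG$, the operator $T_1=D_w\cG(w,\tau)$ is Fredholm of index $0$.
\end{lemma}

\begin{proof}
The principal parts of the first two components of $T_1$ are the pullbacks by $\Psi$ of $(u-yu_y)\Delta$ and $(u-yu_y)\partial_\nu$. So for $s\in[0,1]$ the operator $T_s=(1-s)T_0+sT_1$ is uniformly elliptic, with a uniformly oblique boundary condition. The coefficients of $T_s-T_0$ tend to $0$ as $|x|\to\infty$, in $C^{0,\mu}$ in the interior and in $C^{1,\mu}$ on the boundary.

Let $\chi(x)$ be an even cutoff, equal to $1$ for $|x|\le R-1$ and to $0$ for $|x|\ge R$, with $R$ large. We apply Schauder estimates to $\chi\dot w$ and Lemma \ref{Linv} to $(1-\chi)\dot w$, and obtain
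\[
\|\dot w\|_{\cX}\le C\big(\|T_s\dot w\|_{\cY}+\|\dot w\|_{C^{1,\mu}(S\cap\{|x|\le R\})}\big).
\]
The last term is compact, so every $T_s$ is semi-Fredholm. The index is constant in $s$ and vanishes at $s=0$.
\end{proof}

\section{The continuation argument}

\begin{lemma}\label{Lcomp}
The set $Z=\cG^{-1}(0)\subset\cO\times[0,1]$ is compact.
\end{lemma}

\begin{proof}
Let $(w_n,\tau_n)\in Z$, with associated bands $(\vp_n,u_n)$. Since $u_n(0,0)\ge a$, Proposition \ref{Pneck}, \eqref{H0} and \eqref{Hphi} give a uniform positive lower bound for $\vp_n$. By Corollary \ref{Ccomp}, $\vp_n$ and $u_n$ are bounded in $C^{2,\alpha}$. Every limit of translates satisfies $u-yu_y>0$ on the closure of its domain, so $u_n-y\partial_yu_n$ has a uniform positive lower bound. It follows from \eqref{param} that $w_n$ is bounded. The implicit function theorem, applied to $u_n(x,\eta e^w)=e^wV(\eta)$, then shows that $w_n$ is bounded in $C^{2,\alpha}(S)$.

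Let $x_n\to+\infty$. By Proposition \ref{Pfar} and \eqref{almost}, $\beta\int_{x_n-R}^{x_n+R}J_n\to0$ for every $R$. As in Lemma \ref{Ldiss}, the translates by $x_n$ converge to the flat solution, so $w_n(x_n,\cdot)\to0$. This applies to any sequence in $Z$. Hence the functions $w_n$ tend to $0$ at infinity uniformly in $n$.

Since $\mu<\alpha$, a subsequence of $(w_n,\tau_n)$ converges in $\cX\times[0,1]$ to some $(w,\tau)$, and $w$ describes a band. By \eqref{ident}, \eqref{strict} and \eqref{mono}, $w\in\cO$.
\end{proof}

\begin{proposition}\label{Pexist}
For every $\beta\in(0,1/\rho]$ and $a\in(0,M]$ there is a band with coefficients $(b_0+\beta,g_0)$ and $u(0,0)=a$.
\end{proposition}

\begin{proof}
At $\tau=0$ we have $g=f$ and $u(0,0)=M$, so $H(0)\ge H_*$ by \eqref{H0}. Also $H'=bJ\ge0$ by \eqref{Hprime}, and $H\to H_*$ at infinity. Hence $J\equiv0$ and $u=V$. So $w=0$ is the only zero of $\cG(\cdot,0)$, and it is nondegenerate by Lemma \ref{Linv}.

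By Lemmas \ref{Lfred} and \ref{Lcomp}, the homotopy invariance of the degree modulo $2$ gives a zero at $\tau=1$. We recall the argument. Choose a finite-dimensional space $W\subset\cY$ such that $\operatorname{Im}D_w\cG+W=\cY$ on the compact set $Z$. Near $Z$, the set $\cG^{-1}(W)$ is a $C^1$ manifold of dimension $\dim W+1$, with boundary in $\{\tau=0\}\cup\{\tau=1\}$. Give it a compatible smooth structure, approximate $\cG$ in $C^1$ by a smooth map into $W$, and take a regular value close to $0$. If $Z$ had no point with $\tau=1$, its preimage near $Z$ would be a compact one-dimensional manifold with exactly one boundary point, which is impossible.
\end{proof}

\section{Pinching the neck and proof of the main results}

Let $(\vp_n,u_n)$ be given by Proposition \ref{Pexist} with $a=\beta=1/n$, for $n$ large. Let $(\vp,u)$ be a limit as in Corollary \ref{Ccomp}, with $x_n=0$. From now on we keep only its right half,
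\[
D=\{(x,y):\ x>0,\ |y|<\vp(x)\},\qquad\Gamma=\{(x,\vp(x)):\ x>0\}.
\]

\begin{lemma}\label{Lhalf}
We have $\vp(0)=0$, and $\vp>0$ in $(0,+\infty)$.
\end{lemma}

\begin{proof}
Since $u(0,0)=0$, we have $\vp(0)=0$ and $u(0,\cdot)\equiv0$. Suppose that $\vp(x_1)=0$ for some $x_1>0$. Then $H_n(x_1)\to0$ by \eqref{Hphi}, and $E_n(x_1)\to0$ by Proposition \ref{Pneck}. By the lower bound in \eqref{adb}, $u_x=0$ in $(0,x_1)\times\R$. So $u=0$ there, which contradicts the density of $\{\vp>0\}$.
\end{proof}

Thus $u$ solves \eqref{P} in $D$ with coefficients $(b_0,g_0)$, classically up to $\partial D\setminus\{0\}$. It inherits the bounds $u\le A$, $|\nabla u|\le L$, $\vp\le Y$ and \eqref{hess}. We now show that the origin is a regular point. The argument is modeled on the linear behavior of harmonic functions at boundary points with an exterior tangent ball \cite[Chapter 11]{CS05}.

\begin{proposition}\label{Ptip}
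The domain $D$ is $C^{2,\alpha}$, $u\in C^{2,\alpha}_{loc}(\overline D)$, and $|\nabla u|=1$ on all of $\partial D$. If $f$ is $C^\infty$, so are $D$ and $u$.
\end{proposition}

\begin{proof}
\textbf{Step 1:} $x=o(y)$ as $z=(x,y)\to0$ along $\Gamma$.

Let $\chi_\delta$ be a standard radial cutoff, equal to $1$ for $2\delta\le|z|\le1/2$ and supported in $\delta\le|z|\le1$. Put $\zeta=\chi_\delta\,x/|z|^2$. Green's formula gives
\[
\int_{\partial D}\zeta=\int_D\big(u\Delta\zeta-\zeta\Delta u\big).
\]
The function $x/|z|^2$ is harmonic away from $0$ and locally integrable, and $\Delta u$ is bounded. On $B_{2\delta}$ we have $u\le2L\delta$ and $|\Delta\zeta|\le C\delta^{-3}$. So the right-hand side is bounded as $\delta\to0$, and
\[
\int_{\Gamma\cap B_{1/2}}\frac{x}{|z|^2}<+\infty .
\]
If $z_0\in\Gamma$ is close to $0$ and $x_0\ge\ep|z_0|$, then $\Gamma$ has length at least $\ep|z_0|/2$ in $B_{\ep|z_0|/2}(z_0)$. This part contributes at least $\ep^2/9$ to the integral. Hence such points cannot accumulate at $0$.

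\textbf{Step 2:} $\partial D$ is $C^1$.

Suppose that the unit tangent has horizontal component of size at least $\ep$ at a point of $\Gamma$ of height $y$. By \eqref{hess}, this component keeps its sign and has size at least $\ep/2$ along an arc of length $\ep y/C$. On this arc $x$ varies by at least $\ep^2y/(2C)$. By Step 1 this cannot happen arbitrarily close to $0$. So the tangent becomes vertical, and near the origin $D=\{x>\ell(y)\}$, with $\ell\in C^1$ and $\ell(0)=\ell'(0)=0$. In particular $\nabla u=-\nu\to(1,0)$ along $\partial D$.

\textbf{Step 3:} $\nabla u(z)\to(1,0)$ as $z\to0$ in $\overline D$.

Integrating \eqref{hess} along horizontal segments that start at $\partial D$, we get
\begin{equation}\label{cone}
|\nabla u(z)-(1,0)|\le C\ep+o(1)\quad\text{as }z\to0\text{ with }x\le\ep|y|.
\end{equation}
Any sequence of rescalings $u(r\,\cdot)/r$ with $r\to0$ has a subsequence that converges in $C^1_{loc}(\{x>0\})$. The limit is harmonic and lies between $0$ and $Lx$. By odd reflection and Liouville's theorem it equals $\lambda x$ for some $\lambda$. Taking $z=r(\ep,1)$ in \eqref{cone} gives $|\lambda-1|\le C\ep$ for all $\ep>0$, so $\lambda=1$. Hence $\nabla u\to(1,0)$ in every cone $\{x\ge\ep|y|\}$. Together with \eqref{cone}, this proves the claim.

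We have shown that $u\in C^1(\overline D)$. The coefficients $b_0$ and $g_0$ are regular on $\{x\ge0\}\supset\overline D$, so repeated use of Lemma \ref{Lreg} finishes the proof.
\end{proof}

\begin{proposition}\label{Pasym}
If $f(t)\ge0$ for $M\le t\le\limsup_{x\to+\infty}u(x,0)$, then $\vp(x)\to d$ as $x\to+\infty$.
\end{proposition}

\begin{proof}
Proposition \ref{Pfar} is uniform in $n$, so the flux of $u$ tends to $H_*$. By \eqref{Hphi}, $\vp$ is bounded away from $0$ at infinity. Hence any sequence of translates by $x_j\to+\infty$ has a subsequence that converges in $C^2_{loc}$. The limit $v$ solves \eqref{P} with $b=0$ and $g=f$ in a domain $\{|y|<\phi(x)\}$, where $\inf\phi>0$. It has uniform $C^{2,\alpha}$ bounds and constant flux $H_*$, and $v_y<0$ in $D^+=\{0<y<\phi(x)\}$. Limits of translates of $v$ have the same properties. It suffices to prove that $v_x\equiv0$, since then $\phi\equiv d$.

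Extend $\omega$ by $0$ for $t\ge M$, and define on $\overline{D^+}$ the function
\[
\Theta(x,y)=\int_0^y\Big(\frac{v_y^2-v_x^2+1}2-F(v)\Big)dy'-\int_{v(x,y)}^\infty\omega(t)\,dt .
\]
It is $C^1$, it vanishes on $y=\phi(x)$, and it is nonpositive on $y=0$. The first integral has $x$-derivative $v_xv_y$ and Laplacian $-2f(v)v_y$. Therefore, in $\{v\le M\}$ and with $\omega=\omega(v)$,
\begin{equation}\label{theta}
\nabla\Theta=\Big(v_x(v_y+\omega),\ \frac{(v_y+\omega)^2-v_x^2}2\Big),\qquad|\nabla\Theta|=\frac{(v_y+\omega)^2+v_x^2}2 .
\end{equation}
Using $\omega'=-f/\omega$, we also find
\[
\Delta\Theta=-\frac{2f(v)}{\omega(v)}|\nabla\Theta|\ \text{ in }\{v<M\},\qquad\Delta\Theta=-2f(v)v_y\ge0\ \text{ in }\{v>M\}.
\]
By \eqref{theta}, $\Theta$ has no critical point in $D^+\cap\{v=M\}$. So if $\Theta$ attains its supremum in $D^+$, it is constant, by the strong maximum principle.

If $\sup\Theta>0$, a limit of translates would attain a positive supremum at an interior point, which is impossible. Hence $\Theta\le0$, and the maximum is attained on $y=\phi(x)$. There $\omega=|\nabla v|=1$, so \eqref{theta} gives
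\[
\partial_\nu\Theta=-\nabla v\cdot\nabla\Theta=-(1+v_y)\le0 .
\]
By Hopf's lemma $\Theta$ vanishes at interior points, and so $\Theta\equiv0$. Then $v\ne M$ in $D^+$, hence $v<M$ there, and \eqref{theta} gives $v_x\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Put $\Phi(r)=\vp(x(r))$. With the coefficients \eqref{rot}, Theorem \ref{T2} follows from Lemma \ref{Lhalf} and Propositions \ref{Ptip} and \ref{Pasym}.

For Theorem \ref{T1} let $h_0=Y/\pi$. The constant $Y$ of Proposition \ref{Pheight} does not depend on $h$. For $h>h_0$, take the solution with coefficients \eqref{heli} and regard $D$ as a domain of the $(r,y)$ plane. The map
\[
(r,y,\theta)\mapsto(re^{i\theta},\,h\theta+y)\in\mathbb C\times\R=\R^3
\]
is a diffeomorphism from $(0,+\infty)\times(-\pi h,\pi h)\times\R$ onto an open set, and it is proper on $\overline D\times\R$. So the image $\Omega$ of $D\times\R$ is a domain as regular as $D$. By Section 2, $U=qu$ is a bounded solution of \eqref{main} in $\Omega$. Statements (ii) and (iii) follow from Propositions \ref{Ptip} and \ref{Pasym}, since $q\to1$ at infinity.

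Finally, the diffeomorphism $(\xi,x_3)\mapsto(e^{-ix_3/h}\xi,x_3)$ of $\mathbb C\times\R$ maps $\Omega$ onto $\Omega_0\times\R$, where $\Omega_0=\{re^{-iy/h}:(r,y)\in D\}$. The planar domain $\Omega_0$ is bounded by a single properly embedded line. By the Schoenflies theorem, a diffeomorphism of the plane maps it onto a half-plane. This proves (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C3}]
It suffices to treat $N=3$. Choose $\delta>0$ and a locally $C^{1,\alpha}$ function $\tilde f$ equal to $f$ on $[0,\delta]$. If $f(0)>0$, we require $f(0)/2\le\tilde f\le2f(0)$ and put $f_c(t)=\tilde f(c^2t)$. If $f(0)=0<f'(0)$, we require $f'(0)t/2\le\tilde f(t)\le2f'(0)t$ and put $f_c(t)=\tilde f(ct)/c$.

In both cases $f_c$ satisfies Assumption 1 with Neumann constant $1$, and Assumption 2(b) with $\Lambda$ and $p$ independent of $c$. By Lemma \ref{Lsup}, the solution $U_c$ constructed in Theorem \ref{T1} for $f_c$ satisfies $U_c\le A_0$, with $A_0$ independent of $c$. The function $U=c^2U_c(\cdot/c)$ in the first case, and $U=cU_c$ in the second, solves \eqref{main} with $\tilde f$ in place of $f$. For small $c$ we have $U\le\delta$, so $\tilde f(U)=f(U)$.
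\end{proof}

\end{document}
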